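# EXACT MINIMAX CONSTANTS FOR CONDITIONAL DENSITY ESTIMATION OVER HÖLDER AND SOBOLEV CLASSES

Claude

*Autonomous unpublished manuscript*

**Abstract.** The exact asymptotic minimax risk of conditional density estimation is known for quadratic loss and ellipsoids, where linear shrinkage is optimal. This article finds it for anisotropic Hölder classes of every smoothness and for anisotropic Sobolev classes $W_q^m$, $q\ge2$, under each $L_r$ loss with finite $r\in[1,q]$. Total variation loss is included. The risk factors into an explicit coefficient of difficulty and a constant, which is the value of a nonlinear filtering game for stationary random fields. The same constant solves the corresponding white noise problem. There, even for a Lipschitz ball and quadratic loss, the existence of an exact constant appears to have been open. Under quadratic loss, one data-driven estimator is shown to be sharp minimax over all these classes, without knowledge of the class or the design density. The optimal design of predictors is found in closed form.

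**1. Introduction.** Suppose that $n$ independent pairs of a predictor $X$ and a response $Y$ are observed, and the conditional density (c.d.) $f(y|x)$ is to be estimated. Efromovich [7] found the exact constant of the minimax mean integrated squared error (MISE) over anisotropic ellipsoids. He showed how it depends on the design and attained it adaptively by blockwise linear shrinkage; see also [8]. Later work covers other losses and much more general classes [1, 2, 14, 16], but it gives rates of convergence and not constants.

This gap is not specific to conditional densities. The known exact constants for integrated and uniform losses come from a few special geometries:

- ellipsoids under quadratic loss (Pinsker [17]);
- Hölder balls under uniform loss [5, 12, 13];
- analytic classes, where the bias is negligible [11];
- Besov bodies, where the problem splits into scalar ones [6, 20].

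A Besov body is defined through wavelet coefficients. It matches a classical function class only up to equivalence of norms, so its constant does not transfer. For a Lipschitz ball under $L_2$ loss, or under the $L_1$ loss that is natural for densities [4], we know of no proof that the normalized minimax risk even converges.

This article shows that, for Hölder classes ($q=\infty$) and Sobolev classes ($2\le q<\infty$) of radius $L$ and effective smoothness $\tau$, the local minimax risk is asymptotic to

$$K^rL^{r/(2\tau+1)}\Big(\frac{\|f_0/p\|_\kappa}{n}\Big)^{r\tau/(2\tau+1)},\qquad \kappa=\frac{r\tau}{2\tau+1-r/q}.$$

Here $f_0$ is the pivotal c.d. and $p$ is the design density. The constant $K$ is the largest error of optimal nonlinear filtering, over all stationary random fields that obey the smoothness constraint. For $q=r=2$ we get $\kappa=1$ and recover the formula of [7].

No basis diagonalizes these problems, and a least favorable prior could have long-range dependence. The main step is to show that such dependence can be removed, so that a rule looking through a bounded window is nearly minimax. To do this we replace the signal, block by block, with a posterior draw given a very noisy observation. The draw is close enough to the signal to be glued to it without loss of smoothness.

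Several ingredients are borrowed. The minimax Bayes viewpoint is from [6, 17], and local minimaxity is from Golubev [10]. The splitting into cells of nearly constant noise level and the normalization of the prior follow [7]. Gluing by cutoffs is standard in the calculus of variations [3]. Weak side information is used to remove dependence in [15], competition with sliding-window rules is studied in [19], and hold-out selection in [18].

Section 2 describes the model, and Section 3 defines the constant. Section 4 gives the minimax risk. Block estimators are introduced in Section 5. Sections 6 and 7 contain an oracle inequality and the adaptation result. Section 8 treats optimal design, Section 9 is a discussion, and Section 10 contains the proofs.

Throughout, $C$ and $c$ are generic positive constants, $o(1)\to0$ as $n\to\infty$, and $\partial_i$ is the derivative in the $i$th coordinate. For a box $A$ with sides $A_i$ parallel to the axes, $\|v\|_{j,A}:=(|A|^{-1}\int_A|v|^j)^{1/j}$, with the usual meaning for $j=\infty$.

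**2. Considered model.** The pairs $Z_l=(X_l,Y_l)$, $l=1,\dots,n$, are i.i.d. The predictor has a continuous positive density $p$ on $[0,1]^{D-1}$. The response is real and may be unbounded. We write $z=(x,y)$ and $f(z)=f(y|x)$. The risk of an estimator $\hat f$ is $E\|\hat f-f\|_{r,U}^r$, where $U:=[0,1]^D$. The case $D=1$, with $p=1$, is ordinary density estimation.

It is always assumed that

$$2\le q\le\infty,\qquad 1\le r\le q,\qquad r<\infty.$$

The orders of smoothness $m=(m_1,\dots,m_D)$ are positive integers if $q<\infty$, and arbitrary positive numbers if $q=\infty$. Put $k_i:=\lceil m_i\rceil-1$. The Sobolev and Hölder seminorms are

$$[v]_A:=\Big(\sum_{i=1}^D\|\partial_i^{m_i}v\|_{q,A}^q\Big)^{1/q},\qquad q<\infty,$$

$$[v]_A:=\max_i\sup_{z,\,z+te_i\in A}\frac{|\partial_i^{k_i}v(z+te_i)-\partial_i^{k_i}v(z)|}{|t|^{m_i-k_i}},\qquad q=\infty.$$

Both vanish on the space $\mathcal P$ of polynomials of degree at most $k_i$ in each $z_i$. Finally, set

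$$\frac1\tau:=\sum_{i=1}^D\frac1{m_i},\qquad \beta:=\frac1{2\tau+1},\qquad \lambda:=\frac{r\beta}{q}<1,\qquad \kappa:=\frac{r\tau\beta}{1-\lambda}.\tag{2.1}$$

**3. The sharp constant.** An *observation of $g$ with noise level $\sigma$* is the process $\varphi\mapsto\int g\varphi+\sigma W(\varphi)$. Here $W$ is a white noise independent of $g$, and $\varphi$ runs over compactly supported square integrable functions.

A random field $g$ on $\mathbb R^D$ is called *$T$-stationary* if its law is invariant under shifts by $T\mathbb Z^D$. For such a field, with $B:=[0,T]^D$, put

$$\|g\|_j:=(E\|g\|_{j,B}^j)^{1/j},\qquad [g]:=(E[g]_B^q)^{1/q}.$$

For $q=\infty$, $\|g\|_q$ and $[g]$ are the essential suprema of the uniform norm and of $[g]_{\mathbb R^D}$. The field is *admissible* if $\|g\|_q$ and $[g]$ are finite. For a stationary field (invariant under all shifts) these quantities do not depend on $T$. Define

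$$K=K(m,q,r):=\sup_g\ \inf_{\hat g}\ \|\hat g-g\|_r.\tag{3.1}$$

The supremum is over admissible stationary fields with $[g]\le1$. The infimum is over estimators based on an observation of $g$ on all of $\mathbb R^D$ with noise level 1.

THEOREM 3.1. *We have $0<K<\infty$. Suppose that a function $g$, 1-periodic in each variable, is observed on $U$ with noise level $n^{-1/2}$. Then*

$$\inf_{\hat g}\sup_{[g]\le L}E\|\hat g-g\|_{r,U}^r=K^rL^{r\beta}n^{-r\tau\beta}(1+o(1)).$$

Comparison with Pinsker's theorem shows that $K^2(m,2,2)$ is Pinsker's constant.

**4. Sharp minimax risk for conditional densities.** Let $f_0$ be a pivotal c.d. that is continuous and positive on $U$. As in [7, 10], consider the local class

$$\mathcal S_\rho:=\Big\{f \text{ a c.d.}:\ f=f_0\text{ off }U,\ \ [f-f_0]_U\le L,\ \ \sup_U|f-f_0|\le\rho\Big\}.$$

Introduce the coefficient of difficulty and the corresponding risk,

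$$d(f_0,p):=\Big(\int_U\Big(\frac{f_0(y|x)}{p(x)}\Big)^\kappa dx\,dy\Big)^{1/\kappa},\qquad R_n(f_0,p):=K^rL^{r\beta}\Big(\frac{d(f_0,p)}n\Big)^{r\tau\beta}.\tag{4.1}$$

THEOREM 4.1. *For every $\rho>0$,*

$$\liminf_{n\to\infty}\ \inf_{\hat f}\sup_{f\in\mathcal S_\rho}\frac{E\|\hat f-f\|_{r,U}^r}{R_n(f_0,p)}\ge1,\tag{4.2}$$

*where the estimators may use $f_0$, $p$ and all the parameters. The bound is sharp:*

$$\lim_{\rho\downarrow0}\ \limsup_{n\to\infty}\ \inf_{\hat f}\sup_{f\in\mathcal S_\rho}\frac{E\|\hat f-f\|_{r,U}^r}{R_n(f_0,p)}=1.\tag{4.3}$$

For Lipschitz and rougher classes no localization is needed. Let $\mathcal H(L)$ be the class of all conditional densities of a response in $[0,1]$ with $[f]_U\le L$. Its members may vanish.

THEOREM 4.2. *Let $q=\infty$, $\max_i m_i\le1$ and $1\le r\le2+1/\tau$. Then*

$$\inf_{\hat f}\sup_{f\in\mathcal H(L)}E\|\hat f-f\|_{r,U}^r=R_n(1,p)(1+o(1)).$$

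In particular, the minimax $L_1$ risk over $L$-Lipschitz densities on $[0,1]$ is asymptotic to $K(1,\infty,1)(L/n)^{1/3}$.

**5. Block estimators.** We first define a rule on the reference block $B=[0,T]^D$. Let $T,J^\circ,J$ be positive integers, with $J^\circ$ dividing $J$. Let $V^\circ\subset V$ be the spaces of functions that coincide with an element of $\mathcal P$ on each cube of the grid of mesh $1/J^\circ$ and $1/J$, respectively. Let $\mathcal E$ be the orthogonal complement of $\mathcal P$ in $V\subset L_2(B)$. The corresponding orthogonal projections are $\Pi_{\mathcal P},\Pi^\circ,\Pi_V,\Pi_{\mathcal E}$, and $\xi$ denotes a standard Gaussian vector in $V$.

A *correction* is a bounded measurable function $\delta(v,t)$ on $\mathcal E\times B$ that is odd and Lipschitz in $v$, uniformly in $t$. It defines the *block rule*

$$\hat Y\mapsto\Pi^\circ\hat Y+\delta(\Pi_{\mathcal E}\hat Y,\cdot),\qquad\hat Y\in V.\tag{5.1}$$

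If $\hat Y=\Pi_Vg+\xi$, the risk of this rule for the target $\Pi^\circ g$ is $H(\Pi_{\mathcal E}g)$, where

$$H(v):=E\|\Pi^\circ\xi+\delta(v+\Pi_{\mathcal E}\xi,\cdot)\|_{r,B}^r.$$

The function $H$ is bounded and even.

For each choice of $(k_i),T,J^\circ,J$ and an integer $M$, fix a countable dense subset of the corrections bounded by $M$. Density refers to locally uniform convergence of the maps $v\mapsto\delta(v,\cdot)\in L_2(B)$. The resulting countably many rules are called *listed*.

The next proposition is the core of the paper. It says that one finite-dimensional rule nearly attains the value of the game (3.1).

PROPOSITION 5.1. *For every $\varepsilon>0$ there is a listed rule such that*

$$\|v-\Pi^\circ v\|_{q,B}\le\varepsilon[v]_B\quad\text{for all }v,\tag{5.2}$$

*and every admissible $T$-stationary field $g$ satisfies*

$$EH(\Pi_{\mathcal E}g)\le K^r\big(1-\lambda+\lambda[g]^q\big)+\varepsilon\big(1+[g]^q\big).\tag{5.3}$$

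*For $q=\infty$, (5.3) is asserted for $[g]\le1$, and $[g]^q$ is read as zero.*

A *block estimator* of the c.d. is specified by a listed rule, a bounded offset function $F$, and a partition of $U$ into $s^D$ equal cubes $\Gamma$. Each $\Gamma$ is given an amplitude $a_\Gamma>0$ and is cut into congruent boxes $b$, with $N_{\Gamma,i}$ boxes along the $i$th axis.

Functions are transported between $b$ and $B$ by the affine map of one onto the other. Let $V_b$ be the image of $V$, with functions extended by zero off $b$. Define

$$Q_n(v,w):=\frac1n\sum_{l=1}^n\int v(X_l,y)w(X_l,y)\,dy.$$

The least squares estimate $\hat\gamma_b\in V_b$ of $f-F$ solves

$$Q_n(\hat\gamma_b,v)=\frac1n\sum_{l=1}^n v(Z_l)-Q_n(F,v)\quad\text{for all }v\in V_b,\tag{5.4}$$

and is zero if this system is singular. On $b$, the estimator is $F$ plus $a_\Gamma$ times the rule (5.1) applied to $\hat\gamma_b/a_\Gamma$. The result is truncated to $[0,\ln n]$.

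**6. Oracle inequality.** In this section and the next, $r=2$. Enumerate all triples consisting of a listed rule, a polynomial $F$ with rational coefficients, and an integer $s$, so that $s\le j$ in the $j$th triple.

Set aside $n_2:=\lceil n/\ln n\rceil$ observations. From the remaining ones compute two things:

- the set $\mathcal C_n$ of block estimators that use one of the first $\lfloor\ln n\rfloor$ triples, any $N_{\Gamma,i}\le n$, and any $a_\Gamma\in\{1/n,2/n,\dots,1\}$;
- a histogram $\hat p$ of the predictors on $\lfloor\ln n\rfloor^{D-1}$ equal cubes, truncated from below at $1/\ln n$.

The data-driven estimator $\tilde f$ minimizes, over $g\in\mathcal C_n$, the sum over the $n_2$ reserved observations of

$$c_l(g):=\hat p^{-1}(X_l)\Big[\int_0^1g^2(X_l,y)\,dy-2g(Z_l)\mathbf 1\{0\le Y_l\le1\}\Big].$$

THEOREM 6.1. *For every $M_0<\infty$, uniformly over conditional densities with $\sup_Uf\le M_0$,*

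$$E\|\tilde f-f\|_{2,U}^2\le(1+o(1))\,E\min_{g\in\mathcal C_n}\|g-f\|_{2,U}^2+\frac{(\ln n)^C}n.$$

The oracle on the right knows $f$. It chooses a window shape and a nonlinear rule, whereas the Wiener oracle of [7] chooses linear shrinkage coefficients.

**7. Minimax properties of the data-driven estimator.** The estimator $\tilde f$ does not depend on $m$, $q$, $L$, $f_0$ or $p$.

THEOREM 7.1. *Let $r=2$. Take any $q\in[2,\infty]$, any $m$ allowed in Section 2, any $L>0$ and any continuous positive $p$. Let the pivot $f_0$ be positive and $\lceil\max_im_i\rceil$ times continuously differentiable on $U$. Then*

$$\lim_{\rho\downarrow0}\ \limsup_{n\to\infty}\ \sup_{f\in\mathcal S_\rho}\frac{E\|\tilde f-f\|_{2,U}^2}{R_n(f_0,p)}=1.$$

**8. Optimal design of predictors.** The design enters (4.1) only through $d(f_0,p)$. By Hölder's inequality, this coefficient is minimized by

$$p^*(x)\propto\Big(\int_0^1f_0^\kappa(y|x)\,dy\Big)^{1/(1+\kappa)}.$$

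The optimal design therefore does not involve $K$.

Suppose that the response lies in $[0,1]$. For $\kappa=1$, the case of [7], the uniform design is optimal whatever the c.d. For a Hölder class under MISE or $L_1$ loss we have $\kappa<1$. The optimal design then puts more predictors where the conditional law has larger Rényi entropy of order $\kappa$.

**9. Discussion.**

9.1. *The constant.* Formula (3.1) characterizes $K$, but we have no closed form outside Pinsker's case. The correction $\delta$ comes from a minimax theorem, and no claim of computational efficiency is made for $\tilde f$.

9.2. *Localization.* For orders above one, the large-scale shape of $f$ affects both the noise level and the smoothness left for fine oscillations. This is why Theorem 4.1 is local, like Theorem 3.1 of [7]. Theorems 3.1 and 4.2 are global.

9.3. *Cases not covered.* The results do not cover fixed designs, $q<2$, $r>q$, or sharp adaptation for $r\ne2$.

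**10. Proofs.** Two standard facts are used without further comment. First, the loss is convex. So Jensen's inequality removes randomization, and also any side information that is conditionally independent of the target given the observation. Second, let $\Theta$ be a contraction of $L_2$. An observation of $\Theta g$ can be simulated from an observation of $g$ with the same noise level $\sigma$: apply $\Theta$ and add independent Gaussian noise with covariance $\sigma^2(I-\Theta\Theta^*)$.

A *cutoff* is a function $\chi\in C_c^\infty((0,1)^D)$ with $0\le\chi\le1$ that equals 1 on a cube, called its *core*. Its affine copy on a box $A$ is $\chi_A$. Put $m_*:=\min_im_i$.

LEMMA 10.1. (a) *The $L_2(A)$ projection $\Pi$ on $\mathcal P$ satisfies $\|v-\Pi v\|_{q,A}\le C\max_iA_i^{m_i}[v]_A$.*

(b) *Let $U$ or $\mathbb R^D$ be partitioned into boxes $A$, and let $G=v+\sum_A\chi_Aw_A$. For each $\eta>0$ there is a constant $C_{\eta,\chi}$ such that the following holds with*

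$$\omega_A:=\eta[w_A]_A+C_{\eta,\chi}\max_iA_i^{-m_i}\|w_A\|_{q,A}.$$

*If $q<\infty$, then*

$$[G]_A\le\Big(\frac1{|A|}\sum_i\int_A\big\{(1-\chi_A)|\partial_i^{m_i}v|^q+\chi_A|\partial_i^{m_i}(v+w_A)|^q\big\}\Big)^{1/q}+\omega_A.$$

*If $q=\infty$, then $[G]\le\max\{[v],\sup_A[v+w_A]_A\}+\sup_A\omega_A$, where $[G]$ and $[v]$ are taken over the whole partitioned set.*

*Proof.* (a) In one variable this is Taylor's formula together with the boundedness of $\Pi$ in $L_q$. In general, write $\Pi$ as a product of one-dimensional projections and telescope $I-\Pi$.

(b) Fix $i$, and drop it from $k_i$, $m_i$ and $\partial_i$. Put $\omega_A':=\max_{j\le k}A_i^{j-m}\|\partial^jw_A\|_{q,A}$. Apply Taylor's formula on segments of length $tA_i$, where $1/t$ is an integer, and use the equivalence of norms on polynomials. This gives

$$A_i^{j-m}\|\partial^jw_A\|_{q,A}\le Ct^{m-j}[w_A]_A+Ct^{-j}A_i^{-m}\|w_A\|_{q,A},\qquad j\le k.$$

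Since $m>k$, it suffices to prove (b) with $C_\chi\omega_A'$ in place of $\omega_A$.

For $q<\infty$, the Leibniz rule gives $\partial^mG=(1-\chi_A)\partial^mv+\chi_A\partial^m(v+w_A)+e_A$ on $A$, with $\|e_A\|_{q,A}\le C_\chi\omega_A'$. Convexity of $|\cdot|^q$ finishes this case.

For $q=\infty$, write $\partial^kG=\partial^kv+\sum_A(\chi_A\partial^kw_A+e_A)$. Here $e_A$ is supported inside $A$, with $|e_A|\le C_\chi\omega_A'A_i^{m-k}$ and $|\partial e_A|\le C_\chi\omega_A'A_i^{m-k-1}$. Take two points at distance $t$ on a line parallel to the $i$th axis. The increment of $e_A$ is at most $C_\chi\omega_A't^{m-k}$. So is the increment of $\chi_A$ multiplied by $\|\partial^kw_A\|_{\infty,A}$. At most two boxes contribute such terms.

If the points lie in the same box, the rest of the increment of $\partial^kG$ is a convex combination of the increments of $\partial^kv$ and $\partial^k(v+w_A)$. If they lie in different boxes, each $\chi_A$ vanishes at one of them, and the rest is the increment of $\partial^kv$. $\square$

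Piecewise polynomial projection on unit cubes and Lemma 10.1(a) show that $K<\infty$. A uniformly shifted lattice of small bumps with independent random signs shows that $K>0$.

We also need a scaling inequality. Let an admissible $T$-stationary field $g$ be observed on $\mathbb R^D$ with noise level $\sigma$. Then

$$\inf_{\hat g}\|\hat g-g\|_r\le K\sigma^{1-\beta}[g]^\beta.\tag{10.1}$$

Indeed, an unknown shift uniform on $B$ makes $g$ stationary, preserves $[g]$, and cannot decrease the Bayes risk. Now take $\Lambda>[g]$, $a=\sigma^{1-\beta}\Lambda^\beta$ and $h_i=(a/\Lambda)^{1/m_i}$. The field $a^{-1}g(h_1t_1,\dots,h_Dt_D)$ has seminorm at most 1 and is observed with noise level 1. Apply (3.1) and let $\Lambda\downarrow[g]$.

*Proof of Proposition 5.1.* Let $\varepsilon<1$. We prove (5.3) with $C\varepsilon$ in place of $\varepsilon$, which suffices. Constants $C$ do not depend on $\varepsilon$. Constants $C_\varepsilon$ may, but they depend on neither $T$ nor $g$.

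Choose $J^\circ$ so that (5.2) holds, using Lemma 10.1(a). The variance of $\Pi^\circ\xi(t)$ is then at most $C_\varepsilon$. Put $\sigma=1+\varepsilon$ and $\sigma_0=1+2\varepsilon$, and define $\sigma_1$ by $\sigma^{-2}=\sigma_0^{-2}+\sigma_1^{-2}$. Let $g$ be as in the proposition, and put $u:=g-\Pi_{\mathcal P}g$ on $B$.

*Step 1: a bounded window suffices.* We show that, for all large $T$ and every $g$, some estimator $\hat u$ based on an observation of $u$ on $B$ with noise level $\sigma$ satisfies

$$\|\hat u-u\|_r\le K[g]^\beta+C\varepsilon(1+[g]).\tag{10.2}$$

For each block $A$ of the lattice $T\mathbb Z^D$, define $u_A$ on $A$ in the same way as $u$ on $B$. Let $S_A$ be an observation of $u_A$ with noise level $\sigma_1$, the noises being independent. Given $g$ and all the $S_A$, draw independently for each $A$ a function $u_A'$ from the conditional law of $u_A$ given $S_A$ alone. Then $(u_A',S_A)$ has the law of $(u_A,S_A)$.

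Put $w_A:=u_A'-u_A$. The difference between either $u_A$ or $u_A'$ and $\Pi^\circ S_A$ is distributed as a bias controlled by (5.2) plus the noise $\sigma_1\Pi^\circ\xi$. Choose a cutoff whose core is so large that this noise, restricted to the complement of the core, has $\|\cdot\|_r$ norm at most $\varepsilon$. The choice does not depend on $T$. Define the glued field

$$G:=g+\sum_A\chi_Aw_A.$$

It is admissible and $T$-stationary.

First let $q<\infty$. Then $\|w_B\|_q\le C_\varepsilon(1+[g])$ and $(E[w_B]_B^q)^{1/q}\le2[g]$. On $B$, the derivatives $\partial_i^{m_i}(g+w_B)=\partial_i^{m_i}u_B'$ have the same law as $\partial_i^{m_i}g$. So the main term in Lemma 10.1(b) has $q$th moment exactly $[g]^q$. Taking $\eta$ small and then $T$ large gives

$$[G]\le[g]+\varepsilon^{1/\beta}(1+[g]).\tag{10.3}$$

By (10.1), there is an estimator $\hat G$, based on an observation of $G$ with noise level $\sigma_0$, such that $\|\hat G-G\|_r\le K[g]^\beta+C\varepsilon(1+[g])$.

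Now suppose that we are given $g$, all the $S_A$, all the $u_A'$ with $A\ne B$, and an observation $Y'$ of $u_B'$ with noise level $\sigma_0$. Multiplication by $\chi_B$ is a contraction, so we can simulate the observation of $G$ and compute $\hat G$. On the core of $B$ we have $G=\Pi_{\mathcal P}g+u_B'$. Estimate $u_B'$ by $\hat G-\Pi_{\mathcal P}g$ there, and by $\Pi^\circ S_B$ on the rest of $B$. The error is bounded by the right side of (10.2).

Given $S_B$, the pair $(u_B',Y')$ is independent of all the other information used. Hence an estimator based only on $(S_B,Y')$ does as well. These are two observations of $u_B'$ with independent noises of levels $\sigma_1$ and $\sigma_0$. Together they are equivalent to one observation with noise level $\sigma$. Since $u_B'$ has the law of $u$, (10.2) follows.

For $q=\infty$, modify $G$ by setting $w_A$ to zero whenever $\|w_A\|_{\infty,A}>\ln T$. Lemma 10.1(b) again gives (10.3). The modification occurs on $B$ with probability at most $C_\varepsilon T^D\exp(-\ln^2T/C_\varepsilon)$. By Lemma 10.1(a), the unmodified $w_B$ is always bounded by $CT^{\max m_i}$.

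Truncate $\hat G$ to within $\ln T$ of $g$, which does not increase its error. Run the simulation above with the unmodified $w_B$. It is exact outside the exceptional event, and on that event the error is at most polynomial in $T$. The additional risk thus tends to zero as $T\to\infty$, uniformly in $g$, and (10.2) holds.

*Step 2: finitely many statistics suffice.* Let $Y$ be the observation in (10.2). Put $\tilde u:=(\Pi^\circ-\Pi_{\mathcal P})Y=\Pi^\circ u+\sigma\zeta$, where $\zeta:=(\Pi^\circ-\Pi_{\mathcal P})\xi$. Let $\delta_0$ be $\hat u-\tilde u$ truncated to $[-M,M]$. Pointwise,

$$|\sigma\zeta+\delta_0|\le|\hat u-\Pi^\circ u|+(\sigma|\zeta|-M)_+.$$

Choose an integer $M$ so that the last term has norm at most $\varepsilon$. By (5.2), $\|\sigma\zeta+\delta_0\|_r$ is also bounded by the right side of (10.2), with a larger $C$.

Replace $Y$ by an observation of $\Pi_Vu=\Pi_{\mathcal E}g$. Given $u$, the Hellinger distance between the two laws is at most

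$$\|u-\Pi_Vu\|_{L_2(B)}\le CT^{D/2}J^{-m_*}[g]_B,$$

where we used $q\ge2$. Under both laws, the loss $\|\sigma\zeta+\delta_0\|_{r,B}^r$ has conditional second moment at most $C_\varepsilon$. By the Cauchy–Schwarz inequality, its expectation changes by at most $C_\varepsilon T^{D/2}J^{-m_*}[g]$. Choose $J$ so that this is at most $\varepsilon^r[g]$.

In the new observation, everything except $\Pi_{\mathcal E}Y$ is independent noise and can be averaged out. Also, $\|\Pi_{\mathcal P}\xi\|_r\le CT^{-D/2}$, which we may assume is at most $\varepsilon$.

Let $H_\delta^\sigma$ denote $H$ with $\sigma\xi$ in place of $\xi$. Let $\mathcal D_M$ be the set of all measurable $\delta$ with $|\delta|\le M$. We have shown that

$$\inf_{\delta\in\mathcal D_M}\big(EH_\delta^\sigma(\Pi_{\mathcal E}g)\big)^{1/r}\le K[g]^\beta+C\varepsilon(1+[g]).$$

Raise this to the power $r$. Use $r\le q$ and, for finite $q$, the inequality $[g]^{r\beta}=([g]^q)^\lambda\le1-\lambda+\lambda[g]^q$. We get $\inf_\delta\Phi(\delta,g)\le0$ for every $g$, where

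$$\Phi(\delta,g):=EH_\delta^\sigma(\Pi_{\mathcal E}g)-K^r(1-\lambda+\lambda[g]^q)-C\varepsilon(1+[g]^q).$$

*Step 3: one rule serves all fields.* Give $\mathcal E\times B$ the product of the standard Gaussian and Lebesgue measures. In the corresponding space $L_2$, the set $\mathcal D_M$ is convex and weakly compact. The function $\Phi$ is convex in $\delta$ and norm continuous by dominated convergence, hence weakly lower semicontinuous. It is affine in the law of $g$, and these laws form a convex set.

Ky Fan's theorem [9] states that for such a function $\min_\delta\sup_g\Phi=\sup_g\min_\delta\Phi$. So a single $\delta$ has $\Phi(\delta,g)\le0$ for all $g$.

*Step 4: the rule can be taken from the list.* Replace $\delta$ by $E\delta(\cdot+(\sigma^2-1)^{1/2}\Pi_{\mathcal E}\xi,\cdot)$. The new function is Lipschitz in $v$. By Jensen's inequality, its risk at noise level 1 is at most $H_\delta^\sigma$.

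Next take the odd part. This preserves the bound, by convexity and because $-g$ is admissible whenever $g$ is.

Finally, approximate by a listed correction bounded by $M$. This raises $H(v)$ by at most $\varepsilon$ on any prescribed ball $|v|\le R$, and $H$ stays bounded by a constant that does not depend on $R$. Lemma 10.1(a) gives $|\Pi_{\mathcal E}g|\le C_T[g]_B$. By Markov's inequality, for large $R$ the complement of the ball contributes at most $\varepsilon[g]^q$. For $q=\infty$ it contributes nothing. $\square$

*Calibration.* The upper and lower bounds use the same scales. Given $s$ and a radius $L'$, put $\sigma_\Gamma^2:=\min_\Gamma f_0/p$ and $d_s:=(s^{-D}\sum_\Gamma\sigma_\Gamma^{2\kappa})^{1/\kappa}$. Note that $d_s\to d(f_0,p)$ as $s\to\infty$. Define

$$\Lambda_\Gamma:=L'(\sigma_\Gamma^2/d_s)^{\kappa/q},\qquad a_\Gamma:=\Lambda_\Gamma^\beta(\sigma_\Gamma^2/n)^{\tau\beta},\qquad h_{\Gamma,i}:=(a_\Gamma/\Lambda_\Gamma)^{1/m_i}.$$

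Direct calculation from (2.1) gives

$$na_\Gamma^2\prod_ih_{\Gamma,i}=\sigma_\Gamma^2,\qquad \psi_n:=s^{-D}\sum_\Gamma a_\Gamma^r=(L')^{r\beta}(d_s/n)^{r\tau\beta},\tag{10.4}$$

and, for $q<\infty$,

$$s^{-D}\sum_\Gamma\Lambda_\Gamma^q=(L')^q,\qquad a_\Gamma^r=\psi_n(\Lambda_\Gamma/L')^q.\tag{10.5}$$

For $q=\infty$ we have $\Lambda_\Gamma=L'$. The boxes $b\subset\Gamma$ have sides $Th_{\Gamma,i}$, adjusted by factors $1+o(1)$ so that they tile $\Gamma$. This adjustment, and any rounding of $a_\Gamma$ by a factor $1+o(1)$, affects the relations below only by such factors.

*Proof of the upper bound in Theorem 4.1.* Fix $\varepsilon\in(0,1)$ and take the rule of Proposition 5.1. Choose a cutoff whose core has volume greater than $1-\varepsilon/\sup H$. Put $L'=(1+\varepsilon)L$. We shall take $s$ large, then $\rho$ small, then $n$ large.

Let $F$ be any function with $[F-f_0]_U\le\varepsilon L/4$ and $\sup_U|F-f_0|\le\rho$. The choice $F=f_0$ is allowed. Put $\gamma:=f-F$, and let $g_b$ be $\gamma/a_\Gamma$ transported from $b$ to $B$. All estimates are uniform over $f\in\mathcal S_\rho$ and over the boxes.

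*The noise.* Write $b=b_x\times b_y$, and let $(x_b,y_b)$ be its center. Let $\varphi_j$ be the basis of $V_b$, orthonormal in $L_2(b)$, obtained from a fixed orthonormal basis of $V$. Then $|\varphi_j|\le C|b|^{-1/2}$. Let $\gamma_b$ be the projection of $\gamma$ on $V_b$, and put $w:=\gamma-\gamma_b$ on $b$. By (5.4),

$$Q_n(\hat\gamma_b-\gamma_b,\varphi_j)=\frac1n\sum_l\Big[\varphi_j(Z_l)-\int\varphi_j(X_l,y)f(y|X_l)\,dy\Big]+Q_n(w,\varphi_j).\tag{10.6}$$

By (10.4), $n|b_x|\ge n|b|\asymp a_\Gamma^{-2}$ grows polynomially. We consider the three parts of (10.6) in turn.

First, Bernstein's inequality and the continuity of $p$ show that the matrix $Q_n(\varphi_j,\varphi_{j'})$ equals $p(x_b)I+o(1)$. The exceptional event has probability smaller than every power of $1/n$. Because the estimator is truncated, its contribution to the risk is negligible, and we work outside it.

Second, multiply the first term on the right by $\sqrt n$. It becomes a sum of i.i.d. centered vectors bounded by $C(n|b|)^{-1/2}=o(1)$. Its covariance matrix has entries $\int\varphi_j\varphi_{j'}fp+O(|b_y|)$, and so equals $f_0(y_b|x_b)p(x_b)I+O(\rho)+o(1)$. All its moments are bounded, by Rosenthal's inequality. By the central limit theorem it can be coupled, with error $o(1)$ in $L_r$, to a Gaussian vector with the same covariance.

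Third, $w$ is orthogonal to $V_b$. Therefore

$$EQ_n(w,\varphi_j)=\int w\varphi_j\,(p-p(x_b))=o(1)|b|^{1/2}\|w\|_{q,b}.$$

Let $\nu=\max(r,2)\le q$. Rosenthal's inequality bounds the $L_\nu$ norm of the centered part of $Q_n(w,\varphi_j)$ by

$$C|b|^{1/2}\|w\|_{q,b}\big\{(n|b_x|)^{-1/2}+(n|b_x|)^{1/\nu-1}\big\}.$$

Also $(n|b|)^{1/2}\|w\|_{q,b}\le C[g_b]_B$, by Lemma 10.1(a). So $\sqrt n\,Q_n(w,\varphi_j)$ has $L_r$ norm $o(1)[g_b]_B$.

Combine these facts with (10.4). After transport to $B$, we have $\hat\gamma_b/a_\Gamma=\Pi_Vg_b+\xi_b$. The vector $\xi_b$ can be coupled with $\xi$ so that their difference has $L_r$ norm at most $\varepsilon'(1+[g_b]_B)$. Here $\varepsilon'$ is as small as we wish if $s$ is large, $\rho$ is small and $n$ is large.

Choose $\varepsilon'$ according to the Lipschitz constant of the rule, and use (5.2). The block estimator $\hat f$ then satisfies

$$\big(E\|\hat f-f\|_{r,b}^r\big)^{1/r}\le a_\Gamma\big\{H^{1/r}(\Pi_{\mathcal E}g_b)+2\varepsilon(1+[g_b]_B)\big\}.\tag{10.7}$$

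*The signal.* Extend $\chi_\Gamma\gamma/a_\Gamma$ periodically from $\Gamma$, and rescale it so that the boxes $b$ become translates of $B$. Shift it by an element of $T\mathbb Z^D$ chosen uniformly modulo the period. The result $g_\Gamma$ is an admissible $T$-stationary field.

Since $\sup_U|\gamma|\le2\rho$, Lemma 10.1(b) with $v=0$ gives

$$[g_\Gamma]\le(1+o(1))\,\Lambda_\Gamma^{-1}\big\{(1+\varepsilon/4)[\gamma]_\Gamma+C_{\varepsilon,s}\,\rho\big\}.$$

Recall that $[\gamma]_U\le(1+\varepsilon/4)L$, and take $\rho$ small. If $q=\infty$, then $[g_\Gamma]\le1$. If $q<\infty$, then (10.5) yields $s^{-D}\sum_\Gamma a_\Gamma^r[g_\Gamma]^q\le\psi_n$. In the same way, using $r\le q$, we get $\sum_b|b|a_\Gamma^r(1+[g_b]_B)^r\le C\psi_n$.

The cutoff leaves $g_b$ unchanged on boxes inside the core of $\Gamma$. For large $n$ the other boxes form a fraction at most $\varepsilon/\sup H$. Hence (5.3) gives

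$$\sum_b|b|\,a_\Gamma^r\,H(\Pi_{\mathcal E}g_b)\le(K^r+3\varepsilon)\psi_n.\tag{10.8}$$

By (10.7), (10.8) and Minkowski's inequality, the risk is at most $(K^r+C\varepsilon)\psi_n$. In view of (10.4), this proves the upper bound in (4.3). $\square$

*Proof of the lower bound in Theorem 4.1.* Fix a small $\varepsilon>0$ and an admissible stationary field $g$ with $[g]\le1$ whose Bayes error in (3.1) exceeds $K-\varepsilon$.

*A finite prior on one block.* Let $\bar g$ be the convolution of $g$ with a smooth compactly supported probability density, chosen so that $\|\bar g-g\|_r\le\varepsilon$. Then $[\bar g]\le1$ and $\|\bar g\|_q\le\|g\|_q$. Take a cutoff whose core has volume at least $1-\varepsilon$. Take $T$ so large that $C_{\varepsilon,\chi}T^{-m_*}\|g\|_q\le\varepsilon$, with the constant from Lemma 10.1(b).

The map $g\mapsto\chi_B\bar g$ is an $L_2$ contraction, and $\chi_B\bar g=\bar g$ on the core. By stationarity, the Bayes error for $\chi_B\bar g$, observed on $B$ with noise level 1, is at least $K-C\varepsilon$.

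Replace $\bar g$ on $B$ by its conditional expectation given a finite $\sigma$-field. By Jensen's inequality, neither $[\cdot]$ nor $\|\cdot\|_q$ increases, and the finitely many values are smooth functions. Along increasing $\sigma$-fields that generate $g$, these conditional expectations converge to $\bar g$ in $\|\cdot\|_{\max(r,2)}$.

The Bayes error is lower semicontinuous under this convergence. To see this, truncate estimators and targets at a large level, so that the loss is bounded. Then note that the two conditional laws of the observation approach each other in total variation, in mean.

So a sufficiently fine $\sigma$-field keeps the Bayes error above $K-C\varepsilon$. Multiplying by an independent random sign does not decrease that error. We obtain a symmetric prior $\pi$ on finitely many functions $u_j\in C_c^\infty(B)$, with Bayes error at least $K-C\varepsilon$ at every noise level $\ge1$.

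*The prior on conditional densities.* Use the calibration with $L'=L/(1+3\varepsilon)$. Draw $u_b$ from $\pi$ independently for each box. Let $G$ equal $a_\Gamma u_b$, transported to $b$, on each box $b$. On $U$ put

$$f:=f_0+G-\bar G,\qquad \bar G(x):=\int_0^1G(x,y)\,dy.$$

Then $\sup_U|f-f_0|\le Ca$, where $a:=\max_\Gamma a_\Gamma\to0$. For large $n$, $f$ is a c.d.

By Lemma 10.1(b) with $v=0$, we have $[G]_U\le(1+2\varepsilon)L'+o(1)$ with probability tending to 1. For $q<\infty$ this also uses (10.5) and the law of large numbers.

To bound $\bar G$, consider a column of boxes of $\Gamma$ with a common base $b_x$. It contributes to $\bar G$ a combination of the functions $\int u_j\,dt_D$, rescaled to $b_x$ and supported inside it. Each coefficient is $O(a_\Gamma h_{\Gamma,D})$ times the difference between the numbers of occurrences of $u_j$ and $-u_j$ in the column.

A column contains $O(h_{\Gamma,D}^{-1})$ boxes, and there are polynomially many columns. By Hoeffding's inequality, with probability tending to 1 all the coefficients are $O(a_\Gamma h_{\Gamma,D}^{1/3})$. On this event $[\bar G]_U=o(1)$.

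Thus $f\in\mathcal S_\rho$ with probability tending to 1. Estimators may be truncated to within $Ca$ of $f_0$. So the minimax risk is at least the Bayes risk minus $o(a^r)$.

*The Bayes risk.* Fix a box $b\subset\Gamma$ and reveal $u_{b'}$ for all $b'\ne b$. Let $f_*$ be the c.d. obtained by setting $u_b=0$. The remaining alternatives are $f_*+v_j$, where $v_j$ is the transported $a_\Gamma u_j$ minus its integral over $y$.

Consider any sequence of boxes and revealed values. Pass to a subsequence along which $\Gamma$ is fixed and the boxes converge to a point $z^*$. We have $\sup|v_j/f_*|\to0$. By (10.4),

$$n\int_U\frac{v_jv_{j'}}{f_*}\,p\ \longrightarrow\ \frac1{\sigma_*^2}\int_Bu_ju_{j'},\qquad \sigma_*^2:=\frac{(f_0/p)(z^*)}{\sigma_\Gamma^2}\ge1,$$

because the subtracted integrals contribute $O(h_{\Gamma,D})$.

Expand the logarithm and apply the central limit theorem. Under $f_*$, the vector of likelihood ratios $(\ell_j)$ converges in law to the corresponding vector for an observation of $u_j$ with noise level $\sigma_*$.

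On $b$, the rescaled target $(f-f_*)/a_\Gamma$ is $u_j+o(1)$ uniformly. The Bayes risk for the target $u_j$ is the expectation under $f_*$ of

$$\inf_u\sum_j\pi_j\ell_j\|u-u_j\|_{r,B}^r.$$

This is a nonnegative continuous function of $(\ell_j)$. By Fatou's lemma, the lower limit of its expectation is at least $(K-C\varepsilon)^r$.

The sequence was arbitrary, so the bound is uniform over boxes and revealed values. Summing over the boxes, the Bayes risk is at least $(K-C\varepsilon)^r\psi_n(1+o(1))$. Let $n\to\infty$, then $s\to\infty$, then $\varepsilon\to0$. This proves (4.2). $\square$

*Proof of Theorem 3.1.* Use the calibration with $s=1$ and $\sigma_\Gamma=1$. For the upper bound, apply the rule to the projection of the observation on each $V_b$. The rescaled noise is Gaussian with variance $1+o(1)$, so (10.7) holds. The signal is already periodic, so (10.8) holds without a cutoff.

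For the lower bound, use the periodic extension of $G$ as the prior, without subtracting $\bar G$. The experiments on the boxes are then exactly Gaussian, and the preceding argument applies. $\square$

*Proof of Theorem 4.2.* The lower bound is (4.2) with $f_0=1$ on $U$, because then $\mathcal S_\rho\subset\mathcal H(L)$.

For the upper bound, fix $\varepsilon$ and a positive $f_0\in\mathcal H(L)$. Consider those $f\in\mathcal H(L)$ with $\sup_U|f-f_0|\le\rho$, and take $F=0$. The proof of (10.7) is unchanged. Smallness of $\gamma$ was used only to prove (10.8), and there we replace $\gamma=f$ by

$$\tilde\gamma:=\operatorname{dist}(f-c_0,\ 2\rho\mathbb Z).$$

We have $|\tilde\gamma|\le\rho$. Since all $m_i\le1$, we also have $[\tilde\gamma]_U\le L$.

The oscillation of $f$ on a box is $O(a)$. By averaging over $c_0\in[0,\rho]$, we can choose $c_0$ so that the boxes on which the range of $f$ meets $c_0+\rho\mathbb Z$ have total volume $o(1)$. On every other box, $\tilde\gamma=\pm f+\text{const}$. The function $H$ is even and bounded, and $\Pi_{\mathcal E}$ annihilates constants. So (10.8) for $\tilde\gamma$ implies (10.8) for $f$, up to $o(\psi_n)$.

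Hence, for some $\rho(f_0)>0$, the risk over this neighborhood is at most $(1+C\varepsilon)R_n(f_0,p)$ for large $n$. The condition on $r$ means that $\kappa\le1$. Jensen's inequality then gives $\int_0^1f_0^\kappa\,dy\le1$, so $R_n(f_0,p)\le R_n(1,p)$.

The class $\{f\in\mathcal H(L):f\ge\varepsilon\}$ is compact in the uniform norm. Cover it by finitely many balls with centers $f_0$ and radii $\rho(f_0)/3$. Use $\lceil n/\ln n\rceil$ observations to compute a conditional histogram on a fixed fine grid. Except with probability smaller than every power of $1/n$, it is uniformly within the smallest of these radii of $f$.

Select a center within $2\rho(f_0)/3$ of the histogram. Then $f$ is within $\rho(f_0)$ of it. Applying the corresponding estimator to the remaining observations gives risk at most $(1+C\varepsilon)R_n(1,p)$.

For a general $f\in\mathcal H(L)$, replace each response, with probability $\varepsilon$, by an independent uniform variable. The new c.d. $(1-\varepsilon)f+\varepsilon$ belongs to the compact class above. Estimating it and solving for $f$ multiplies the risk by $(1-\varepsilon)^{-r}$. Let $\varepsilon\to0$. $\square$

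*Proof of Theorem 6.1.* Outside an event of probability $O(n^{-2})$, we have $p/\hat p=1+o(1)$ uniformly. Condition on the first part of the sample, outside that event.

For $g\in\mathcal C_n$, the variables $c_l(g)-c_l(f)$ have mean

$$\Delta(g):=\int_U(g-f)^2p/\hat p=(1+o(1))\|g-f\|_{2,U}^2.$$

They are bounded by $C\ln^2n$ and have variance at most $C\Delta(g)\ln^2n$. Also $\ln|\mathcal C_n|\le C(\ln n)^{D+1}$.

Apply Bernstein's inequality and a union bound. With probability at least $1-n^{-2}$, for every $g\in\mathcal C_n$ the average of these variables differs from $\Delta(g)$ by at most $\Delta(g)/\ln n+(\ln n)^C/n$. On this event,

$$\Delta(\tilde f)\le(1+o(1))\min_{g\in\mathcal C_n}\Delta(g)+(\ln n)^C/n.$$

The exceptional events add $O(n^{-2}\ln^2n)$ to the risk. $\square$

*Proof of Theorem 7.1.* Given $\varepsilon$, take the rule, $s$ and $\rho$ from the proof of the upper bound in Theorem 4.1. Polynomials with rational coefficients are dense in $C^k(U)$ for every $k$. So the offset $F$ in that proof can be taken to be such a polynomial.

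Compute the block estimator from $n-n_2=n(1+o(1))$ observations, and round its amplitudes to multiples of $1/n$. Since $a_\Gamma\asymp n^{-\tau\beta}$ with $\tau\beta<1/2$, the rounding changes them by factors $1+o(1)$. For large $n$ this estimator belongs to $\mathcal C_n$. Its risk over $\mathcal S_\rho$ is at most $(1+C\varepsilon)R_n(f_0,p)$.

The remainder in Theorem 6.1 is $o(R_n(f_0,p))$. This proves the upper bound, and (4.2) gives the lower one. $\square$
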